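% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=1200 \NoBlackBoxes
\def\C{\Bbb C}
\def\P{\Bbb P}
\def\Q{\Bbb Q}
\def\O{\Cal O}
\def\M{\Cal M}
\def\Mb{\overline{\Cal M}}
\def\Wr{\operatorname{Wr}}
\def\Res{\operatorname{Res}}
\def\pr{\operatorname{pr}}

\topmatter
\title Non-tautological Brill--Noether classes on nodal curves\endtitle
\rightheadtext{Non-tautological Brill--Noether classes}
\abstract
Let $\Mb^r_{g,d}$, $d\le g-1$, be the closure in $\Mb_g$ of the locus of
smooth curves with a $g^r_d$, and let $\rho$ be the Brill--Noether number.
We prove that for $\rho\le-45$ and $g\ge9\rho^2$ the class of
$\Mb^r_{g,d}$ is tautological if and only if $r=1$. For $r=2$ the class is
non-tautological whenever $17\le-\rho\le g/8$, although the locus is then
irreducible of the expected codimension and its class on $\M_g$ is
tautological. So the Porteous formula for these loci cannot be extended to
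nodal curves by tautological boundary corrections. The main component of
the space of stable maps to $\P^2$ likewise yields non-tautological classes.
\endabstract
\endtopmatter
\document

In a family of smooth curves, the fibres carrying a $g^r_d$ are detected
by a single map of vector bundles. It goes from the Hodge bundle to the
secant bundle $S^d(\omega)$ on the $d$-fold fibre product. The class of
the Brill--Noether locus $\M^r_{g,d}\subset\M_g$ can therefore be sought
by Porteous' formula.

In \cite{R1} Ran constructed parameter spaces on which the secant bundles
extend over nodal fibres, and in \cite{R2} he developed their intersection
theory. The application he proposes there is to compute the class of the
closure $\Mb^r_{g,d}\subset\Mb_g$. The difficulty is that the degeneracy
locus acquires extraneous components over the boundary. In \cite{R3} he
accounts for these in the hyperelliptic case, and suggests that the method
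extends to all pencils and perhaps to nets.

A calculation of this kind ends with an element of the tautological ring.
Such answers are known for Brill--Noether divisors \cite{HM, EH3} and for
pencils in codimension two \cite{T}. Faber and Pandharipande \cite{FP}
proved that every $[\Mb^1_{g,d}]$ is tautological.

We show that beyond pencils there is in general no such answer. Put
$$m=g-d+r,\qquad k=-\rho=(r+1)m-g,\qquad
k_0=\sum_{i=1}^{\min(r,9)}(10-i).$$
Thus $k_0=17$ for $r=2$, and $k_0\le45$ for all $r$. Our main result,
Theorem 3.1, is that
{\it if $r\ge2$, $k\ge k_0$ and $m\ge3k$, then the cohomology class of
$\Mb^r_{g,d}$ is not tautological, even after restriction to curves of
compact type.} For fixed $k\ge45$ and large $g$, this decides for every
Brill--Noether locus with $\rho=-k$ whether its class is tautological.

Explicit non-tautological algebraic classes were first found by Graber and
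Pandharipande \cite{GP2}, and later in \cite{vZ, Li, A}. These examples are
loci of covers of curves of positive genus. Here the cycles are the
classical Brill--Noether loci, and for $r=2$ the failure of their classes to
be tautological is created entirely by taking the closure.

The proof attaches a variable pointed curve $(C,p)$ of genus 12 to a complete
family of trees with small tails. The family is chosen so that the
glued curve can lie in $\Mb^r_{g,d}$ only if $C$ is hyperelliptic, trigonal
or bielliptic. Over a general bielliptic $C$ we show that this happens a
finite, nonzero number of times. Pulling back $[\Mb^r_{g,d}]$ and pushing
forward to $\M_{12}$ then gives a positive multiple of the bielliptic class,
which is nonzero by van Zelm \cite{vZ}. Tautological classes give zero. The
main work is the finiteness. Most of the limit linear series that occur are
not smoothable, and we have to find the obstruction.

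The use of cuspidal rational curves, limit linear series, and tails of genus
1 and 2 is due to Eisenbud and Harris \cite{EH1, EH2, EH3}. The contraction of
a tail to a monomial cusp is Pinkham's \cite{Pi}. Lemma 1.1 is a variant of
Kato's theorem on Weierstrass points of large weight \cite{Kt}. The existence
of components of $\M^r_{g,d}$ of the expected codimension, which we recover
along the way, is known in a larger range \cite{Pf}.

Section 1 is preliminary. It treats linear series at a bielliptic Weierstrass
point and the corresponding spaces of polynomials. In \S2 we construct the
test family. In \S3 we prove the main theorem and apply it to plane curves.
We work over $\C$, with rational coefficients for Chow groups $CH$ and for
cohomology.

\heading 1. Linear series at a bielliptic point\endheading

Throughout \S\S1--2 we assume $r\ge2$, $k\ge k_0$, $m\ge3k$, and we set
$$\ell=k-k_0,\qquad n=g-12-\ell,\qquad N=n+2\ell=(r+1)m-12-k_0.\tag1.1$$
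Sequences are indexed from 0, and $|\nu|$ always means $\nu_0+\dots+\nu_r$.

Let $(C,p)$ be a smooth pointed curve of genus $\gamma$, and $M$ a line bundle
of degree 0 on $C$. Put
$$e_i=\min\{e:h^0(M(ep))\ge i+1\},\qquad
\lambda_i=\gamma+i-e_i=h^1(M(e_ip)).$$
If $\gamma=1$ then $|\lambda|\le1$. If $\gamma=2$ then $|\lambda|\le3$, with
equality only when $p$ is a Weierstrass point and $\lambda=(2,1,0,\dots)$.

Let $B\subset\M_{12}$ be the bielliptic locus, which is closed and irreducible
of dimension 22. By the Castelnuovo--Severi inequality, a curve $C\in B$ is
neither hyperelliptic nor trigonal, and its double cover $\pi:C\to E$ of an
elliptic curve is unique. We have $K_C=\pi^*\eta$ and
$\pi_*\O_C=\O_E\oplus\eta^{-1}$, with $\deg\eta=11$. Hence all sections of the
pullback of a line bundle of degree at most 10 are pullbacks.

Let $B^\circ\subset B$ be the dense open set where $K_C\not\sim22p$ for every
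ramification point $p$. For $C\in B^\circ$ and such a point $p$, the sequences
$(e_i)$ of $\O_C$ and of $K_C(-22p)$ are respectively
$$\aligned H&=\{0,4,6,8,\dots,20,22,23,24,\dots\},\\
H^*&=\{e\ge0:23-e\notin H\}=\{2,4,\dots,18,20,21,22,24,25,\dots\}.
\endaligned$$
The corresponding sequences $\lambda$ are
$$(12,9,8,\dots,2,1,0,\dots)\quad\text{and}\quad
(10,9,8,\dots,2,1,1,1,0,\dots).$$
The first has $|\lambda|=12+k_0$. So does the second if $r\ge11$.

\proclaim{Lemma 1.1} Let $C$ have genus 12 and be neither hyperelliptic nor
trigonal. Suppose $|\lambda|\ge12+k_0$ for some $M$ and $p$. Then $C$ is
bielliptic and $p$ is a ramification point. If moreover $C\in B^\circ$, then
$|\lambda|=12+k_0$, and either $M=\O_C$, or $r\ge11$ and $M=K_C(-22p)$.
\endproclaim
\demo{proof} The Clifford index of $C$ is at least 2. So $e_i\ge2i+2$ whenever
$i\ge1$ and $\lambda_i\ge2$. It follows that $\lambda_i\le\Lambda_i$ for all $i$,
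where
$$\Lambda=(12,9,8,\dots,2,1,1,1,0,\dots)$$
has total size 59.

We claim that if $\lambda_i=\Lambda_i$ for some $2\le i\le7$, then $C$ is
bielliptic and $M(e_ip)$ is a pullback from $E$. For $i=2,3,4$ this bundle gives
a $g^2_6$, $g^3_8$ or $g^4_{10}$. It has no base points, since the Clifford index
is at least 2. It is not birational, since Castelnuovo's bounds are $10,9,9$.
As $C$ is not trigonal, it maps $C$ two-to-one onto a curve of degree $i+1$ in
$\P^i$, and this curve is elliptic because $C$ is not hyperelliptic. For
$i=5,6,7$, apply the same argument to the residual series and recall that $K_C$
is a pullback.

If $r\le9$, the hypothesis forces $\lambda_i=\Lambda_i$ for all $i\le r$. Then
$M=\O_C$ and $6p$ is a pullback, so $p$ is a ramification point.

If $r\ge10$, then $\lambda_i<\Lambda_i$ for at most two indices $i\le r$. So
equality holds at both members of one of the pairs $\{2,3\},\{4,5\},\{6,7\}$.
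Then $\O(2p)$ and $M$ are pullbacks, and again $p$ is a ramification point.
If $M\ne\O_C$, the only section of $M(2p)$ is a pullback and does not vanish at
$p$. Thus $e_0=2$ and $\lambda_0=10$. Now $|\lambda|\ge57$ forces $r\ge11$ and
$\lambda_i=\Lambda_i$ for all $i\ge1$. In particular $h^0(M(22p))=12$, so
$M(22p)=K_C$.\qed\enddemo

The {\it order set} of a subspace of $\C[[w]]$ is the set of orders of its
nonzero elements. An {\it $H$-algebra} is a subalgebra of $\C[[w]]$ with order
set $H$ that contains $w^{22}\C[[w]]$. An example is the monomial algebra $A_0$
of series with exponents in $H$. For $F\subset\C[[w]]$ put
$$F^\perp=\{f\in\C[[w]]:\Res(ff'w^{-24}dw)=0\text{ for all }f'\in F\}.$$
If $A$ is an $H$-algebra and $u$ is a unit, then $(uA)^\perp$ contains
$w^{24}\C[[w]]$ and has order set $H^*$.

\proclaim{Lemma 1.2} The subspaces $uA$ form a family of dimension at most 24.
For fixed $A$ they form a family of dimension at most 12.\endproclaim
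\demo{proof} The set $H$ has 12 gaps, so the units modulo those of $A$ depend on
12 parameters. It remains to see that $A$ depends on at most 12 parameters.

The algebra $A$ contains an element $f=w^4+\sum\alpha_ew^e$, with
$e=5,7,\dots,21$. This involves 9 parameters. With $v=f^{1/4}$, it also contains
an element $h=v^6+\sum\beta_ev^e$, with $e=7,9,\dots,21$. If $\beta_e$ is the
first nonzero coefficient, then $h^2-f^3$ has odd order $6+e$, so $e\ge17$. This
leaves 3 more parameters. Finally, $f$ and $h$ generate $A$ modulo
$w^{22}$.\qed\enddemo

We recall the classical duality of Wronskians. Let $V$ be a space of rational
functions or Laurent series in $z$, with basis $f_0,\dots,f_r$. Its dual
$V^\vee$ has the basis
$$f_i^\vee=\Wr(f_0,\dots,\widehat{f_i},\dots,f_r)/\Wr(f_0,\dots,f_r).$$
One has $f_i^{\vee\vee}=\pm f_i$, and $(GV)^\vee=G^{-1}V^\vee$ for any function
$G$. If the orders of $V$ at a finite point are $b_i$, then those of $V^\vee$ are
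$r-b_i$. The same rule holds for degrees in $z$. We say that a space of
polynomials has {\it ramification} $\nu$ at a point if its orders there are
$r-i+\nu_i$. Its Wronskian then vanishes there to order $|\nu|$.

We treat two cases together. Let $b_0<b_1<\cdots$ enumerate $H$ in {\it case I},
and $H^*$ in {\it case II}. Case II is considered only when $r\ge11$. Put
$$\lambda_i=12+i-b_i,\qquad d_i=m+i-\lambda_i,\qquad w=1/z.$$
Let $\Omega\cong\C^N$ be the Schubert cell of spaces $U\subset\C[z]$ having a
basis of degrees $d_0,\dots,d_r$. The Wronskian $\Wr(U)$, taken monic, has
degree $N$. The space
$$\hat U=w^{r-m+12}\,U^\vee\subset\C[[w]]$$
has orders $b_0,\dots,b_r$.

Let $\Sigma\subset\Omega$ be the set of $U$ such that $\hat U$ lies in some $uA$
in case I, or in some $(uA)^\perp$ in case II. In case I, let
$\Sigma_0\subset\Sigma$ be the subset where one can take $A=A_0$. The set
$\Sigma_0$ is cut out by $\lambda_1+\dots+\lambda_r=k_0$ equations. Indeed, for
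a basis $\hat f_i$ of $\hat U$ with orders $b_i$, the condition is that
$\hat f_i/\hat f_0\in A_0$ for all $i$.

Put $\gamma_a=2$ for $1\le a\le\ell$ and $\gamma_a=1$ for $\ell<a\le n$. For
$x\in\C^n$ and $\Sigma'\subset\Omega$ define
$$G_x=\prod_{a=1}^n(z-x_a)^{\gamma_a},\qquad
W_x=\prod_{a=1}^n(z-x_a)^{2\gamma_a-1},$$
$$I(\Sigma')=\{(x,U)\in\C^n\times\Sigma':\Wr(U)=W_x\}.$$

\proclaim{Proposition 1.3} Let $(\Sigma',c)$ be $(\Sigma,k_0-12)$ or
$(\Sigma_0,k_0)$. Then $\dim I(\Sigma')\le n-c$. The part of $I(\Sigma')$ where two
of the $x_a$ coincide has dimension at most $n-c-1$.\endproclaim
\demo{proof} {\it Step 1: $\Sigma'$ has codimension at least $c$, and is defined
by conditions on leading coefficients.}

Let $\tilde\Omega$ be the affine space of tuples $(g_0,\dots,g_r)$ of monic
polynomials of degrees $d_i$. It is an affine bundle over $\Omega$. Let $J$ be
the space of $(r+1)$-tuples of elements of $1+w\C[w]$ modulo $w^{22}$, and put
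$$\tau:\tilde\Omega\to J,\qquad(g_i)\mapsto(w^{d_i}g_i).$$
This is a coordinate projection. It is surjective because $d_i\ge m-12>21$.

Up to nonzero constants, the dual basis of $\hat U$ has the form $w^{b_i}u_i$
with $u_i\in1+w\C[[w]]$. The $u_i$ modulo $w^{22}$ depend polynomially on
$\tau(g)$ alone. The resulting map $J\to J$ is an automorphism, by double
duality.

Let $F$ be one of the subspaces $uA$ or $(uA)^\perp$. It contains
$w^{b_0+22}\C[[w]]$, and its order set has $\lambda_i$ gaps above $b_i$. So the
condition $w^{b_i}u_i\in F$ consists of $\lambda_i$ independent affine-linear
conditions on $u_i$ modulo $w^{22}$. The total is $12+k_0$ conditions. By Lemma
1.2, the preimage of $\Sigma'$ in $\tilde\Omega$ is $\tau^{-1}(J')$ for a subset
$J'\subset J$ of codimension at least $c$. We now replace $\Sigma'$ and $J'$ by
their closures.

{\it Step 2: if $e\le3\ell+2$, the locus of $U\in\Sigma'$ with
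$z^e\mid\Wr(U)$ has codimension at least $c+e$ in $\Omega$.}

Consider the Grassmannian of $(r+1)$-planes in $\C[z]_{\le m+r}$. In it the
condition $z^e\mid\Wr(U)$ defines a union of Schubert cells of codimension at
least $e$, for the flag given by order of vanishing at 0. Suppose the map from a
fibre of $\tau$ to the Grassmannian is not transverse to such a cell at $(g_i)$.
Then some nonzero conormal vector $\xi$ to the cell annihilates the tangent
space of the fibre.

View $\xi$ as an endomorphism of $\C[z]_{\le m+r}$ with kernel containing $U$ and
image contained in $U$. Being conormal to the cell means that $\xi(z^a)$ is
divisible by $z^{a+1}$ for all $a$. The fibre of $\tau$ contains the directions
$g_i\mapsto g_i+\epsilon z^a$ for $a\le d_i-22$. Pairing $\xi$ with such a
direction gives the coefficient of $g_i$ in $\xi(z^a)$. These all vanish, so
$\deg\xi(z^a)\le a+21$. Hence $U$ contains a nonzero polynomial $z^{a+1}q(z)$
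with $\deg q\le20$.

Monic polynomials of this shape depend on 20 parameters. Containing a given
monic polynomial of degree $d_i$ imposes $d_i-i\ge m-12$ conditions on $U$. So
transversality fails only on a set of codimension at least
$$m-32\ge3k_0+3\ell-32\ge k_0+3\ell+2\ge c+e,$$
where we used $k_0\ge17$. Away from this set, the condition $z^e\mid\Wr(U)$ has
codimension at least $e$ in every fibre of $\tau$. This proves Step 2.

{\it Step 3.} Step 2 remains true with $z^e$ replaced by any monic polynomial
$Q$ of degree $e$. Indeed, scaling the roots of all polynomials acts with
positive weights on $\Omega$ and on the space of such $Q$. It preserves the
closed set of pairs $(Q,U)$ with $U\in\Sigma'$ and $Q\mid\Wr(U)$. Any pair can
thus be moved close to the origin, and fibre dimension is upper semicontinuous.

Now let $K=\{1,\dots,\ell\}\cup\{a,a'\}$ for any two indices $a\ne a'$, and fix
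$(x_i)_{i\in K}$. Take $Q=\prod_{i\in K}(z-x_i)^{2\gamma_i-1}$, which has degree
$\#K+2\ell\le3\ell+2$. The space $U$ determines the remaining $x_i$ up to finitely
many choices. So every fibre of $I(\Sigma')\to\C^K$ has dimension at most
$$N-c-\#K-2\ell=n-c-\#K.$$
Both assertions follow.\qed\enddemo

\proclaim{Proposition 1.4} There is a point $(x^0,U^0)\in I(\Sigma_0)$ such that
the $x^0_a$ are distinct and $U^0$ has ramification $(2,1,0,\dots,0)$ at
$x^0_1,\dots,x^0_\ell$.\endproclaim
\demo{proof} We work in case I and in the Grassmannian above. The closure of
$\Omega$ is a Schubert variety of class $\sigma_\lambda$. Since $12+2\ell\le m$,
the product $\sigma_\lambda\sigma_{2,1}^\ell$ contains
$\sigma_{\lambda+\ell(2,1)}\ne0$.

Schubert varieties defined by ramification at distinct points of $\P^1$ always
meet in the expected dimension \cite{EH1, Theorem 2.3}. Hence, for any distinct
$x_1,\dots,x_\ell$, the $U\in\Omega$ with ramification at least $(2,1)$ at these
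points form a nonempty set of dimension $N-3\ell$. The pairs
$(x,U)\in I(\Omega)$ arising in this way form a set of dimension
$\ell+N-3\ell=n$.

Let $Z$ be an $n$-dimensional component of the closure of this set. It is
invariant under scaling, so it contains the origin. The origin corresponds to
the monomial space, which lies in $\Sigma_0$. As $\Sigma_0$ is cut out by $k_0$
equations, $Z\cap I(\Sigma_0)$ has dimension at least $n-k_0$. By Proposition
1.3, it has a point with distinct $x_a$. At that point the ramification at
$x_a$, for $a\le\ell$, is at least $(2,1)$ and has size 3.\qed\enddemo

\heading 2. Test families\endheading

Fix a smooth curve $C_2$ of genus 2 and an elliptic curve $C_1$. Suppose given
$$(C,p)\in\M_{12,1},\qquad y\in\Mb_{0,n+1},\qquad
q=(q_1,\dots,q_\ell)\in C_2^\ell.$$
Attach to the rational tree $y$ the curve $(C,p)$ at the marking 0, a copy of
$(C_2,q_a)$ at each marking $1\le a\le\ell$, and a copy of $C_1$ at each
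remaining marking. This gives a stable curve $X(C,p,y,q)$ of compact type and
genus $g$.

Let $P\cong\P^1$ be the rational component meeting $C$. Choose a coordinate $z$
on $P$ with $p=\infty$. Retracting the tree onto $P$ sends the other markings to
points $x_1,\dots,x_n\in\C$. Modulo affine changes of $z$, these points define
Kapranov's morphism \cite{Ka}
$$\kappa:\Mb_{0,n+1}\to\P^{n-2},\qquad y\mapsto[x].$$
It identifies $\M_{0,n+1}$ with the complement of the hyperplanes $x_a=x_{a'}$,
and it maps the boundary into these hyperplanes.

\proclaim{Proposition 2.1} Suppose $X=X(C,p,y,q)$ lies in $\Mb^r_{g,d}$, and $C$
is neither hyperelliptic nor trigonal. Then:\par
(i) $C$ is bielliptic and $p$ is a ramification point;\par
(ii) if $C\in B^\circ$, then all $q_a$ are Weierstrass points, and
$(x,U)\in I(\Sigma)$ for some $U$, in case I or in case II.\endproclaim
\demo{proof} Choose a one-parameter smoothing of $X$ whose generic fibre carries
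a $g^r_d$, say $(L,V)$. After base change and resolution we obtain its limit
series \cite{EH2}. This consists of a $g^r_d$, called the aspect,
$(L_R,V_R)$ on each component $R$ of $X$. The vanishing sequences $a_i,b_i$ on
the two sides of a node satisfy $a_{r-i}+b_i\ge d$.

{\it Step 1: proof of (i).} For a node $s$, let $\gamma_s$ be the genus of the
side of $s$ not containing $P$. Let $b^s$ be the vanishing sequence at $s$ on the
side containing $P$, and put
$$\nu^s_i=\gamma_s+i-b^s_i.$$
The ramification weight of $b^s$ is $(r+1)\gamma_s-|\nu^s|$.

If the component beyond $s$ is a tail $R$, the compatibility inequality gives
$$b^s_i\ge e_i,\quad\text{that is,}\quad\nu^s_i\le\lambda_i,\tag2.1$$
where $e_i,\lambda_i$ are those of the degree 0 bundle $L_R(-ds)$ at $s$. So
$|\nu^s|\le1$ for an elliptic tail, and $|\nu^s|\le3$ for a tail of genus 2.

A $g^r_d$ on $\P^1$ has total ramification $(r+1)(d-r)$, by Pl\"ucker's formula.
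If the component $R$ beyond $s$ is rational, with further nodes $s'$, this and
compatibility give
$$|\nu^s|\le\sum_{s'}|\nu^{s'}|.\tag2.2$$
On $P$ itself, Pl\"ucker's formula gives
$$\sum_{s\in P}|\nu^s|\ge(r+1)m=N+12+k_0.\tag2.3$$
The nodes of $P$ other than $p$ contribute at most $3\ell+(n-\ell)=N$. Hence
$|\nu^p|\ge12+k_0$. Now (i) follows from (2.1) and Lemma 1.1, applied to
$M=L_C(-dp)$.

{\it Step 2: the space $U$.} Assume from now on that $C\in B^\circ$. By Lemma
1.1, all the inequalities used in Step 1 are equalities. In particular:

(a) each $q_a$ is a Weierstrass point;

(b) the aspects on rational components are unramified away from the nodes;

(c) either $M=\O_C$ and $b^p$ is an initial segment of $H$, or $r\ge11$,
$M=K_C(-22p)$ and $b^p$ is an initial segment of $H^*$.

The two alternatives in (c) will be cases I and II.

We check that all $\nu^s_i\ge0$, by induction from the tails inward. For a tail
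this is the equality in (2.1). Let $R$ be a rational component beyond $s$. Put
$s$ at infinity on $R$, and let $G=\prod(z-s')^{\gamma_{s'}}$, the product being
over the other nodes of $R$. Then $GV_R^\vee$ has orders $r-i+\nu_i^{s'}\ge0$ at
$s'$, and it is regular elsewhere on $\C$ by (b). So it consists of polynomials.
The degrees of $V_R$ are the $b^s_i$, so those of $GV_R^\vee$ are
$r-i+\nu^s_i$. Thus $\nu^s_r\ge0$. As $\nu^s$ is weakly decreasing, this
completes the induction.

For the same reason, $U=G_xV_P^\vee$ consists of polynomials. Its degrees are
$$(g-12)+r-(d-b^p_i)=d_i,$$
so $U\in\Omega$. It has ramification $\nu^s$ at each finite node $s$ of $P$ and
none at other finite points. Equality in (2.2) then gives $\Wr(U)=W_x$.

The space of local expansions of $V_P$ at $p$ is $w^dV_P$, and
$$w^dV_P=(w^{g-12}G_x)\,\hat U.\tag2.4$$
The factor in parentheses is a unit. So it remains to show that $w^dV_P$ lies in
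some $uA$ in case I, and in some $(uA)^\perp$ in case II.

{\it Step 3: case I.} Let $f_0,\dots,f_r$ be a basis of $V_P$ with orders
$0,4,6,\dots$ at $p$. For $\mu\ge1$, consider the image of
$\operatorname{Sym}^\mu V$ in $H^0(L^\mu)$. The $P$-aspect of its limit series
contains every monomial of degree $\mu$ in the $f_i$. Its line bundle on $C$ is
$\O_C(\mu dp)$. By (2.1), its $i$-th order at $p$ is at least the $i$-th element
of $H$.

Hence the algebra generated by the $f_i/f_0$ has at most ten orders below 22.
Since it has elements of orders 4 and 6, it already has the ten orders
$0,4,6,\dots,20$. Adding $w^{22}\C[[w]]$ to it therefore gives an $H$-algebra
$A$, and $w^dV_P\subset(w^df_0)A$.

{\it Step 4: case II.} By Riemann--Roch, the generic fibre carries an
$m$-dimensional space $V'\subset H^0(\omega\otimes L^{-1})$. This is a
$g^{m-1}_{2g-2-d}$. It has the same $k$ as $V$, and the same $k_0=45$. Its
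degree 0 bundle on $C$ is $K_C(-22p)\otimes M^{-1}=\O_C$.

Steps 1--3 did not use the assumption $m\ge3k$, so they apply to $V'$. The
expansions of $V'_P$ at $p$ thus lie in some $u'A$, and their orders are the
first $m$ elements of $H$. Since $m\ge12$, they span $u'A$ modulo $w^{24}$.

For $f\in V_P$ and $f'\in V'_P$, the product $ff'$ lies in the $P$-aspect of the
canonical series. This aspect consists of sections of
$\omega_P(\sum_{s\in P}2\gamma_ss)$, with poles of order at most 24 at $p$. They
are limits of holomorphic differentials on the nearby smooth fibres. A small
circle around $p$ deforms to a separating loop on those fibres, so the residue of
$ff'$ at $p$ is zero. Hence $w^dV_P\subset(uA)^\perp$, where the unit $u$ is $u'$
times a unit comparing the local trivializations.\qed\enddemo

Next we show that these conditions can be realized. Let $(x^0,U^0)$ be as in
Proposition 1.4, and let $y^0\in\M_{0,n+1}$ be the point with
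$\kappa(y^0)=[x^0]$.

\proclaim{Proposition 2.2} Let $C\in B^\circ$, let $p$ be a ramification point,
and let the $q_a$ be Weierstrass points. Then $X(C,p,y^0,q)$ lies in
$\Mb^r_{g,d}$.\endproclaim
\demo{proof} Write the tails as $(R_a,p_a)$ for $0\le a\le n$, with $R_0=C$. Their
Weierstrass semigroups $H_a$ are $H$, $\langle2,5\rangle$ and
$\langle2,3\rangle$. For $s=(x,c)\in\C^n\times\C^\ell$ with distinct $x_a$, take
the following local coordinates on $\P^1$ at $\infty$ and at the $x_a$:
$$w_0=1/z,\qquad w_a=(z-x_a)+c_a(z-x_a)^2,$$
where $c_a=0$ for $a>\ell$. Let $Y_s$ be the rational curve of arithmetic genus $g$
with a cusp at each of these points, whose local ring consists of the series in
$w_a$ with exponents in $H_a$.

{\it A series on the cuspidal curve.} The space $V^0=G_{x^0}(U^0)^\vee$ is a
base-point-free $g^r_d$ on $\P^1$. Its orders at $x^0_a$ are $0,2,4,5,\dots$ for
$a\le\ell$, and $0,2,3,\dots$ for $a>\ell$. At $\infty$, the ratios of its
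elements to one of order 0 lie in $A_0$, by (2.4) and the definition of
$\Sigma_0$.

At $x^0_a$ with $a\le\ell$, the ratio of an element of order 2 to one of order 0
is proportional to $(z-x^0_a)^2+2c^0_a(z-x^0_a)^3+\cdots$ for a unique $c^0_a$.
With $s^0=(x^0,c^0)$, the map defined by $V^0$ therefore factors through
$Y_{s^0}$. A general hyperplane section is a divisor $D^0$ of $d$ smooth points
with $h^0(Y_{s^0},\O(D^0))\ge r+1$.

{\it Smoothing the curve.} Let $S$ be a small neighbourhood of $s^0$ and $\Delta$
a small disc. Choose a local coordinate $\zeta_a$ on $R_a$ at $p_a$. The plumbing
relations $w_a\zeta_a=t$ define a family of stable curves
$\Cal X\to S\times\Delta$. Its fibres are smooth for $t\ne0$, and its fibre at
$(s^0,0)$ is $X(C,p,y^0,q)$.

The functions $ft^e$, with $f\in H^0(R_a,\O(ep_a))$, are regular near the tail
$R_a$. They span the Rees algebra of the pole filtration at $p_a$. This algebra
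is flat over $\C[t]$, and its fibre at $t=0$ is the monomial algebra of $H_a$ in
$w_a$. So these functions contract the tails and are an isomorphism elsewhere, as
in \cite{Pi}. We obtain a flat proper family $\Cal Y\to S\times\Delta$ that agrees
with $\Cal X$ for $t\ne0$ and has fibre $Y_s$ at $(s,0)$.

{\it Smoothing the series.} The $d$-fold fibre product of the smooth locus of
$\Cal Y$ is a manifold of dimension $n+\ell+1+d$. On it the connecting maps
$H^0(\O_D(D))\to H^1(\O)$ form a map between bundles of ranks $d$ and $g$. The
locus $\Cal D$ where $h^0(\O(D))\ge r+1$ is the locus where this map has a kernel
of dimension at least $r$. So every component of $\Cal D$ has dimension at least
$$n+\ell+1+d-rm=n-k_0+r+1.\tag2.5$$

Consider a point $(s,D)$ of $\Cal D$ over $t=0$. Choose an $(r+1)$-dimensional
subspace of $H^0(Y_s,\O(D))$ containing 1. Multiply it by the monic polynomial
with zero divisor $D$, to get a space $V$ of polynomials of degree at most $d$.
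The orders of $V$ at each cusp lie in $H_a$. The smallest possible orders already
have total weight
$$(r+1)g-(12+k_0)-N=(r+1)(d-r).$$
By Pl\"ucker's formula, $V$ has exactly these orders and no other ramification.
As in Step 2 above, $(x,G_xV^\vee)$ then lies in $I(\Sigma_0)$.

This pair determines $V$, and hence $c$. The divisor $D$ belongs to $\P(V)$. By
Proposition 1.3, the part of $\Cal D$ over $t=0$ has dimension at most $n-k_0+r$.
Comparing with (2.5), we see that $(s^0,0,D^0)$ is a limit of points of $\Cal D$
with $t\ne0$. The corresponding fibres of $\Cal X$ are smooth, carry a $g^r_d$,
and converge to $X(C,p,y^0,q)$.\qed\enddemo

We can now construct the test family. Let $\Gamma=\M^1_{12,3}\subset\M_{12}$ be
the closed locus of hyperelliptic or trigonal curves.

\proclaim{Theorem 2.3} There are a smooth projective variety $T$ of dimension
$k-12$ and a morphism $T\to\Mb_{0,n+1}\times C_2^\ell$ with the following
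properties. Let
$$\M_{12}\ @<\pr<<\ \M_{12,1}\times T\ @>\iota>>\ \Mb_g$$
be the projection and the gluing map. Then:\par
(i) $\pr(\iota^{-1}(\Mb^r_{g,d}))\subset\Gamma\cup B$;\par
(ii) the fibre of $\iota^{-1}(\Mb^r_{g,d})$ over each point of $B^\circ$ is finite
and nonempty.\endproclaim
\demo{proof} Put $j=k_0-12$. Let $\Xi\subset\P^{n-2}$ be the constructible set of
points $\kappa(y)$ such that $X(C,p,y,q)\in\Mb^r_{g,d}$ for some $C\in B^\circ$,
$p$ and $q$. Proposition 2.1 holds for every choice of the affine coordinate $z$.
So Proposition 1.3 shows that $\Xi$ has codimension at least $j$. It also shows
that the intersection of $\Xi$ with the hyperplanes $x_a=x_{a'}$ has codimension
at least $j+1$ in $\P^{n-2}$.

The point $[x^0]$ lies on none of these hyperplanes. Projecting from it, we see
that a general $j$-plane $\Pi$ through $[x^0]$ meets $\Xi$ in finitely many
points, none of them on the hyperplanes.

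Let $T_0$ be a resolution of the closure of $\Pi\cap\M_{0,n+1}$ in
$\Mb_{0,n+1}$, chosen to be an isomorphism over $\Pi\cap\M_{0,n+1}$. Only finitely
many points of $T_0$ map to $\Xi$, and $y^0$ is a point of $T_0$. Put
$T=T_0\times C_2^\ell$, which has dimension $j+\ell=k-12$.

Proposition 2.1 gives (i). It also gives the finiteness in (ii), since over
$B^\circ$ the points $p$ and $q_a$ range over finite sets. Nonemptiness is
Proposition 2.2.\qed\enddemo

\heading 3. Brill--Noether classes\endheading

We use the following known results.

(A) Every component of $\M^r_{g,d}$ has codimension at most $k$ in $\M_g$
(Steffen \cite{S}).

(B) The pullback of a tautological cohomology class by a gluing map is a sum of
exterior products of tautological classes \cite{GP2, Proposition 1}.

(C) The tautological ring of $\M_g$ vanishes in codimension greater than $g-2$
(Looijenga \cite{Lo}).

(D) The class $[B]\in H^{22}(\M_{12})$ is non-tautological, and in particular
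nonzero \cite{vZ, Theorem 2}.

(E) For $g\ge6$, the Hurwitz space of smooth triple covers of $\P^1$ of genus
$g$ has $CH^3=0$ \cite{CL, Theorem 1.1(1)}.

In genus 12 this Hurwitz space has dimension 25, and it maps properly onto the
non-hyperelliptic part of $\Gamma$. The hyperelliptic locus has dimension 23. It
has $CH^1=0$, because its coarse space is a finite quotient of $\M_{0,26}$. So (E)
and excision give
$$CH_{22}(\Gamma)=0.\tag3.1$$

\proclaim{Theorem 3.1} Let $r\ge2$ and $k=-\rho(g,r,d)$. Assume $k\ge k_0$ and
$g-d+r\ge3k$. Then $\M^r_{g,d}$ has components of codimension $k$. If these are
$Z_1,\dots,Z_h$, and $m_1,\dots,m_h$ are any positive rational numbers, then
$$\sum m_i[\overline Z_i]\in H^{2k}(\Mb_g)$$
is not tautological, and neither is its restriction to the locus of curves of
compact type. In particular $[\Mb^r_{g,d}]$ is not tautological, in cohomology or
in the Chow ring.\endproclaim
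\demo{proof} In the notation of Theorem 2.3, the map $\pr$ is proper of relative
dimension $k-11$. So we can define
$$\Phi=\pr_*\iota^*:H^{2k}(\Mb_g)\to H^{22}(\M_{12}).$$
This factors through restriction to curves of compact type. If $\alpha$ is
tautological, then $\Phi(\alpha)$ is tautological by (B), and hence zero by (C).

Let $Z$ be a component of $\M^r_{g,d}$ of codimension $k$. The stack
$\M_{12,1}\times T$ is smooth of dimension $22+k$, and $\Mb_g$ is smooth. So
$\iota^*[\overline Z]$ is represented by a refined intersection class in
$CH_{22}(\iota^{-1}(\overline Z))$ \cite{F, Ch.\ 8}. By Theorem 2.3(i), its
pushforward comes from $CH_{22}(\Gamma\cup B)$. By (3.1), that group is spanned
by $[B]$. Thus
$$\Phi([\overline Z])=c_Z[B].$$

The coefficient $c_Z$ can be computed over $B^\circ$. There
$\iota^{-1}(\overline Z)$ has finite fibres by Theorem 2.3(ii), so it has
dimension at most 22. The intersection is therefore proper there. All its
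components have dimension exactly 22, dominate $B$, and occur with positive
multiplicity. Hence $c_Z\ge0$, and $c_Z>0$ as soon as $\iota^{-1}(\overline Z)$
has a point over $B^\circ$.

By Theorem 2.3(ii), some component $Z$ of $\M^r_{g,d}$, of a priori unknown
codimension, has such a point. At that point $\iota^{-1}(\overline Z)$ has
dimension at least $22+k-\operatorname{codim}Z$ and at most 22. So
$\operatorname{codim}Z\ge k$, and equality holds by (A). Therefore
$$\Phi\Big(\sum m_i[\overline Z_i]\Big)=c\,[B]\quad\text{with }c>0,$$
and this is nonzero by (D).

Finally, the tautological ring is graded, and the codimension $k$ part of the
fundamental class of $\Mb^r_{g,d}$ is a sum of the above form.\qed\enddemo

By Serre duality, every Brill--Noether locus has a representation with
$d\le g-1$.

\proclaim{Corollary 3.2} Let $r\ge1$, $d\le g-1$, $\rho(g,r,d)\le-45$ and
$g\ge9\rho^2$. Then $[\Mb^r_{g,d}]$ is tautological if and only if $r=1$.
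\endproclaim
\demo{proof} For $r=1$ the locus is the image of a space of admissible covers of
$\P^1$, and its class is tautological by \cite{FP}. For $r\ge2$ we have
$k\ge45\ge k_0$. Also $m\ge r+1$, so $m^2\ge g+k>9k^2$. Thus Theorem 3.1
applies.\qed\enddemo

For nets we can locate the failure precisely at the boundary.

\proclaim{Corollary 3.3} Suppose $k=2g+6-3d$ satisfies $17\le k\le g/8$. Then
$\M^2_{g,d}$ is irreducible of codimension $k$, and its general member is the
normalization of a plane curve of degree $d$. Its class in $CH^k(\M_g)$ is
tautological. The class of its closure in $H^{2k}(\Mb_g)$ is not.\endproclaim
\demo{proof} Here $g=3m-k$ and $d=2m-k+2$. The hypotheses are those of Theorem
3.1, which gives the last assertion.

By (A), every component of $\M^2_{g,d}$ has dimension at least $3g-3-k=3d+g-9$.
We compare this with the loci of curves having a $g^2_d$ of each possible kind.
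Covers of curves of positive genus depend on at most $2g-2$ moduli. Curves of
gonality at most $d/2$ depend on at most $2g+d-5$. Both numbers are less than
$3d+g-9$, because $k<m$. Reduced irreducible plane curves of degree $d'$ and
geometric genus $g$ form an irreducible family of dimension $3d'+g-1$ \cite{H}.
So their normalizations depend on at most $3d'+g-9$ moduli.

It follows that $Z=\M^2_{g,d}$ is the closure of the image of the Severi variety
of degree $d$, and has codimension exactly $k$. Moreover, its general member has
finitely many series $g^2_d$, all birational and base-point-free.

On the $d$-fold fibre product of the universal smooth curve, consider the locus
where the map from the Hodge bundle to $S^d(\omega)$ has rank at most $d-2$. It
lies over $Z$. Its general fibre has dimension 2, so over a dense open subset of
$Z$ it has the expected codimension $2m$. Multiply its Porteous class by the
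square of the relatively ample class $\sum K_i$, where $K_i$ is the relative
canonical class of the $i$-th factor, and push forward to $\M_g$. The result is a
positive multiple of $[Z]$. It is tautological, because the Chern classes of
$S^d(\omega)$ are polynomials in the $K_i$ and the diagonals
\cite{R1, Corollary 2.5}.\qed\enddemo

\remark{Example 3.4} The first case is $\M^2_{136,87}$, of codimension 17. More
generally, $[\Mb^2_{3m-17,\,2m-15}]$ is non-tautological for every $m\ge51$.
\endremark

The Gromov--Witten classes of $\P^2$ in $\Mb_{g,4}$ are tautological, by virtual
localization \cite{GP1}. This fails when the virtual class is replaced by the
fundamental class of the main component.

\proclaim{Corollary 3.5} Let $g,d$ be as in Corollary 3.3. Let
$\Cal V\subset\Mb_{g,4}(\P^2,d)$ be the closure of the locus of maps from smooth
curves that are birational onto their images. Let $\mu:\Cal V\to\Mb_{g,4}$ be the
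forgetful map. Then
$$\mu_*\Big(\prod_{i=1}^4\operatorname{ev}_i^*[\text{\rm pt}]\cap[\Cal V]\Big)
\in H^{2k}(\Mb_{g,4})$$
is not tautological.\endproclaim
\demo{proof} The stack $\Cal V$ is irreducible, and $PGL_3$ acts simply
transitively on quadruples of points in general position. So the fibre of the
evaluation map over such a quadruple is irreducible of dimension $3d+g-5$. By the
proof of Corollary 3.3, it maps generically finitely onto the preimage of
$\Mb^2_{g,d}$ under $\varphi:\Mb_{g,4}\to\Mb_g$. The class in question is thus a
positive multiple of $\varphi^*[\Mb^2_{g,d}]$.

If it were tautological, then so would be
$\varphi_*(\psi_1\psi_2\psi_3\psi_4\cdot\varphi^*[\Mb^2_{g,d}])$. This is a nonzero
multiple of $[\Mb^2_{g,d}]$, contrary to Corollary 3.3.\qed\enddemo

\remark{Remark 3.6} We do not claim that the numerical bounds are sharp. The
bound $k\ge k_0$ is what confines the genus 12 tail to $\Gamma\cup B$, and the
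bound $m\ge3k$ gives room for Propositions 1.3 and 1.4. The cases $k<k_0$ are not
decided here. Neither are those where $k$ is large compared with $m$, such as the
locus of smooth plane curves.\endremark

\Refs
\widestnumber\key{GP2}
\ref\key A\by V. Arena, S. Canning, E. Clader, R. Haburcak, A. Q. Li, S. C. Mok,
C. Tamborini\paper Holomorphic forms and non-tautological cycles on moduli spaces
of curves\paperinfo arXiv:2402.03874\endref
\ref\key CL\by S. Canning, H. Larson\paper Chow rings of low-degree Hurwitz spaces
\jour J. reine angew. Math.\vol789\yr2022\endref
\ref\key EH1\by D. Eisenbud, J. Harris\paper Divisors on general curves and
cuspidal rational curves\jour Invent. Math.\vol74\yr1983\endref
\ref\key EH2\bysame\paper Limit linear series: basic theory
\jour Invent. Math.\vol85\yr1986\endref
\ref\key EH3\bysame\paper The Kodaira dimension of the moduli space of curves of
genus $\ge23$\jour Invent. Math.\vol90\yr1987\endref
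\ref\key FP\by C. Faber, R. Pandharipande\paper Relative maps and tautological
classes\jour J. Eur. Math. Soc.\vol7\yr2005\endref
\ref\key F\by W. Fulton\book Intersection theory\publ Springer\yr1984\endref
\ref\key GP1\by T. Graber, R. Pandharipande\paper Localization of virtual classes
\jour Invent. Math.\vol135\yr1999\endref
\ref\key GP2\bysame\paper Constructions of nontautological classes on moduli
spaces of curves\jour Michigan Math. J.\vol51\yr2003\endref
\ref\key H\by J. Harris\paper On the Severi problem
\jour Invent. Math.\vol84\yr1986\endref
\ref\key HM\by J. Harris, D. Mumford\paper On the Kodaira dimension of the moduli
space of curves\jour Invent. Math.\vol67\yr1982\endref
\ref\key Ka\by M. Kapranov\paper Veronese curves and Grothendieck--Knudsen moduli
space $\overline M_{0,n}$\jour J. Algebraic Geom.\vol2\yr1993\endref
\ref\key Kt\by T. Kato\paper Non-hyperelliptic Weierstrass points of maximal weight
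\jour Math. Ann.\vol239\yr1979\endref
\ref\key Li\by C. Lian\paper Non-tautological Hurwitz cycles
\paperinfo arXiv:2101.11050\endref
\ref\key Lo\by E. Looijenga\paper On the tautological ring of $\M_g$
\jour Invent. Math.\vol121\yr1995\endref
\ref\key Pf\by N. Pflueger\paper Linear series with $\rho<0$ via thrifty
lego-building\paperinfo arXiv:2201.08869\endref
\ref\key Pi\by H. Pinkham\paper Deformations of algebraic varieties with $G_m$
action\jour Ast\'erisque\vol20\yr1974\endref
\ref\key R1\by Z. Ran\paper Geometry on nodal curves
\paperinfo arXiv preprint, October 2002\endref
\ref\key R2\bysame\paper Geometry and intersection theory on Hilbert schemes of
families of nodal curves\paperinfo arXiv:0803.4512\endref
\ref\key R3\bysame\paper Modifications of Hodge bundles and enumerative geometry:
the stable hyperelliptic locus\paperinfo arXiv:1011.0406\endref
\ref\key S\by F. Steffen\paper A generalized principal ideal theorem with an
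application to Brill--Noether theory\jour Invent. Math.\vol132\yr1998\endref
\ref\key T\by N. Tarasca\paper Brill--Noether loci in codimension two
\paperinfo arXiv:1201.4948\endref
\ref\key vZ\by J. van Zelm\paper Nontautological bielliptic cycles
\jour Pacific J. Math.\vol294\yr2018\endref
\endRefs
\enddocument
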